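\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{parc}{}[section]
\newtheorem{para}{}[subsection]
\newtheorem{df}[para]{Definition}
\theoremstyle{plain}
\newtheorem{thmc}[parc]{Theorem}
\newtheorem{thm}[para]{Theorem}
\newtheorem{prop}[para]{Proposition}
\newtheorem{lemma}[para]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\alg}{{\rm alg}}
\newcommand{\T}{\mathcal T}
\newcommand{\step}[2]{\par\smallskip\noindent(#1) {\it #2.}}
\begin{document}
\title{Nash's rationality conjecture in class $C^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
For every finite $r$, we prove that every closed connected smooth manifold is diffeomorphic to a rational real algebraic set that is a $C^r$ submanifold of a Euclidean space. This settles the singular form of Nash's rationality conjecture in all dimensions, with the best possible order of smoothness.
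\end{abstract}
\tableofcontents

\section{Introduction}
\begin{parc}
This paper concerns the conjecture of Nash \cite{Nas52} that every closed connected smooth manifold $M$ is the real locus of a rational variety. We put $n=\dim M$ and assume $n\geq 1$.
\end{parc}

\begin{parc}\label{history}
For nonsingular projective varieties the conjecture is false. This is due to Comessatti \cite{Com14} for $n=2$, to Koll\'ar \cite{Kol98} for $n=3$, and to Viterbo in higher dimensions, see \cite{Kha02}. The following weaker statements are known.
\begin{enumerate}[(a)]
\item The conjecture holds if rationality is dropped \cite{Nas52,Tog73}.
\item It holds if algebraic blow-ups are replaced by differentiable ones. This was proved in \cite{AK91a,BM92} for $n=3$ and by Mikhalkin \cite{Mik97} in general.
\item For $n=3$, it holds for nonprojective algebraic spaces \cite{Kol02}.
\item For $n\leq 3$, it holds up to homeomorphism if singularities are allowed. The case $n=3$ is due to Benedetti and Marin \cite{BM92}.
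\end{enumerate}
A survey is given in \cite[\S 2]{Man14}. We know of no published extension of (d) to $n\geq 4$.
\end{parc}

\begin{parc}\label{history2}
Algebraic cycles behave in a similar way. There are manifolds no nonsingular model of which has all its mod $2$ homology algebraic \cite{BD84,Tei95}, while Akbulut and King \cite{AK91b} found singular models with this property up to homeomorphism. Our main theorem says that neither obstruction can be detected at any finite order of differentiability.
\end{parc}

\begin{thmc}[\ref{final}]\label{main}
Let $M\subset\R^N$ be a closed connected $C^\infty$ submanifold of dimension $n\geq 1$, let $1\leq r<\infty$, and let $\varepsilon>0$. For some $N'\geq N$, there is a $C^r$ embedding $M\to\R^{N'}$, within $\varepsilon$ of the inclusion in the $C^r$ norm, whose image $V$ has the following properties.
\begin{enumerate}[\rm(1)]
\item $V$ is an irreducible real algebraic set with function field $\R(t_1,\ldots,t_n)$.
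\item Every class in $H_*(V;\mathbb Z/2)$ is algebraic.
\end{enumerate}
\end{thmc}

\begin{parc}
Since $V$ is compact, it is isomorphic to the entire real locus of a projective variety birational to $\mathbb P^n_\R$, see (\ref{conv}(2)). Each of (1) and (2) is false for $r=\infty$, see (\ref{sharp}). On the way, we obtain an algebraic form of Mikhalkin's theorem in which no singularities occur.
\end{parc}

\begin{thmc}[\ref{exist}]\label{main2}
Every closed connected $n$-manifold has an iterated blow-up along submanifolds that is diffeomorphic to the real locus of an iterated blow-up of $\mathbb P^n_\R$ along smooth centers.
\end{thmc}

\begin{parc}
{\it Organization.} In Section 2, we collect facts on blow-ups and algebraic approximation, and we show that the centers in Mikhalkin's theorem can be chosen to have models with algebraic cohomology.

In Section 3, we prove (\ref{main2}), keeping track of the correspondences between the centers. The manifolds lying between $M$ and its rational blow-up $X$ receive no algebraic structure. This is how we avoid the obstruction in (\ref{history2}).

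In Section 4, we blow $X$ down. An algebraic approximation of a blow-up has a conical image downstairs. We flatten the cones one center at a time and obtain a $C^r$ manifold. The resulting map is regular only on a cover $X'\to X$ that is bijective on real points, so rationality has been lost.

In Section 5, we move the exceptional divisors so that the cover has a continuous piecewise regular section over them. In Section 6, we use this section to descend the blow-down to $X$.
\end{parc}

\begin{parc}\label{conv}
{\it Terminology and conventions.}
\begin{enumerate}[(1)]
\item Manifolds are closed, $C^\infty$, and equidimensional, but possibly disconnected. Approximation refers to the $C^\infty$ topology unless another one is named. The integer $r\geq1$ is fixed.
\item Algebraic sets, regular maps, and the Zariski topology are as in \cite{BCR98}. From now on, a {\it variety} is a compact nonsingular equidimensional real algebraic set, and the same applies to subvarieties. Every compact algebraic set is isomorphic to an algebraic subset of some $\RP^a$ \cite[2.5.14]{AK92}, hence of a unit sphere. Topological terms refer to the Euclidean topology.
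\item Homology has coefficients in $\mathbb Z/2$, and on manifolds it is identified with cohomology. For a map $S\to Y$ of manifolds, $[S]_Y$ is the image of the fundamental class. We write $w$ for the total Stiefel--Whitney class.
\item The algebraic classes on a variety $Y$ form a subring $H^*_\alg(Y)$ containing $w(Y)$. They are preserved by pullback and pushforward along regular maps. We call $Y$ {\it totally algebraic} if $H^*_\alg(Y)=H^*(Y)$.
\item A set is {\it constructible} if it is a finite union of Zariski locally closed sets. A map on such a set is {\it regulous} if it is continuous and is regular on each piece of a finite partition into Zariski locally closed sets.
\item The nearest point retraction onto a submanifold $S$ of a Euclidean space is $\rho_S$.
\end{enumerate}
\end{parc}

\section{Blow-ups and algebraic approximation}
\subsection{Towers}
\begin{df}
A {\it tower} of length $k$ over a manifold $M$ is a sequence
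\[M_k\to\cdots\to M_0=M,\qquad M_i=\Bl_{Z_i}M_{i-1},\]
where each center $Z_i$ is a submanifold of positive codimension. We call $M_k$ the {\it top} and put $Z_{k+1}=M_k$. The exceptional divisor $F_i\subset M_i$ is a projective bundle over $Z_i$.

The tower is {\it transverse} if $Z_i\to M_j$ is transverse to $F_j$ for $1\leq j<i\leq k+1$. In this case the preimage of $F_j$ is a hypersurface $\Gamma_{ij}\subset Z_i$, and it maps to $Z_j$.
\end{df}

\begin{para}\label{transverse}
If a map on $M_{i-1}$ and its restriction to $Z_i$ are both transverse to a given submanifold, then so is its pullback to $M_i$. Hence any tower can be made transverse by moving $Z_2,Z_3,\ldots$ in turn. Each isotopy carries the upper part of the tower with it and changes the maps only by homotopies.
\end{para}

\begin{para}\label{commute}
Let $Z$ and $B$ be submanifolds of $M$. Assume that $Z$ is either transverse to $B$ or contained in $B$ with positive codimension. Let $B'=\Bl_{Z\cap B}B$ be the strict transform of $B$ in $\Bl_ZM$, and let $Z'$ be the preimage of $Z$ in $\Bl_BM$. Then
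\[\Bl_{B'}\Bl_ZM=\Bl_{Z'}\Bl_BM.\]
Indeed, in adapted coordinates both sides are the blow-up of the product of the two ideals. The same identity holds for varieties. In the first case $Z'=\Bl_{Z\cap B}Z$, and in the second case $Z'$ is a projective bundle over $Z$.
\end{para}

\begin{para}\label{cross}
Consider a transverse tower over $M$ and a submanifold $B\subset M$. After an isotopy of $B$, all the maps $Z_i\to M$ and $\Gamma_{ij}\to M$ are transverse to $B$. Let $B_i\subset M_i$ and $C_i\subset Z_i$ be the preimages of $B$. By (\ref{commute}), we obtain two transverse towers of length $k$:
\begin{enumerate}[(i)]
\item the tower $(B_i)$ over $B$, with centers $C_i$,
\item the tower $(\Bl_{B_i}M_i)$ over $\Bl_BM$, with centers $Z_i'=\Bl_{C_i}Z_i$.
\end{enumerate}
Iterating (ii), we can complete any two towers $W_1\to M$ and $W_2\to M$ to a homotopy commutative square with towers $W\to W_1$ and $W\to W_2$, in which opposite sides have equal length.
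\end{para}

\begin{thm}[{\cite{Mik97}}]\label{mikh}
Any two connected manifolds of the same dimension are joined by a finite sequence of blow-ups and blow-downs along submanifolds.
\end{thm}

\subsection{Algebraic structures}
\begin{df}
An {\it algebraic structure} on a manifold $S$ is an identification of $S$ with a variety. One structure {\it refines} another if the identity map from the first to the second is regular.
\end{df}

\begin{para}
Subvarieties remain subvarieties under refinement. For any variety $Y$, refining $S$ does not change $H^*_\alg(S\times Y)$, because pullback and pushforward along the identity are mutually inverse. By the following classical parity argument, it does not change the constructible subsets either.
\end{para}

\begin{lemma}\label{parity}
The image of a constructible set under an injective regulous map is constructible.
\end{lemma}
\begin{proof}
We may assume that the source is irreducible and Zariski locally closed and that the map is regular. Over a general point of the Zariski closure of the image, the number of real preimages has the parity of the degree. This number is at most $1$, and it equals $1$ on a Zariski dense set. So the image contains a dense Zariski open subset of its Zariski closure. We conclude by induction on the dimension.
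\end{proof}

\begin{thm}\label{NT}
Let $f:S\to Y$ be a smooth map from a manifold to a variety. Assume that $[S]_Y$ is algebraic and that $w(S)\in f^*H^*_\alg(Y)$. Then there are maps arbitrarily close to $f$ that are regular for some algebraic structure on $S$.
\end{thm}
\begin{proof}
The relative Nash--Tognoli theorem, \cite[4.1]{BT80} or \cite[2.8.4]{AK92}, gives this conclusion whenever $f$ is bordant to a regular map from a variety. That our hypotheses imply this is known from \cite{IS88}, and we recall the reason.

Choose maps $S_\lambda\to Y$ representing a basis of $H_*(Y)$, such that a subfamily of regular maps represents a basis of the algebraic classes. By \cite{CF64}, $f$ is bordant to $\coprod A_\lambda\times S_\lambda\to Y$, and the $A_\lambda$ can be taken to be varieties. Remove the terms of the subfamily and those in which $A_\lambda$ bounds. Every Stiefel--Whitney monomial of the remainder still has algebraic pushforward. If the remainder is nonempty, let $d$ be the least dimension of an $A_\lambda$ in it. A monomial $w_I$ of degree $d$ pushes forward to $\sum_{\dim A_\lambda=d}w_I[A_\lambda]\,[S_\lambda]_Y$. This is not algebraic for a suitable $I$, a contradiction.
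\end{proof}

\begin{para}\label{jets}
Let $Z$ be a subvariety of a nonsingular algebraic set. A smooth map $f$ from a neighborhood of $Z$ to $\R^a$ is {\it regular to order $m$ along $Z$} if it has the same $m$-jet along $Z$ as a regular map $f_0$. Correcting one order at a time, we see that this holds if the derivatives of $f$ of order $\leq m$ along regular vector fields are regular on $Z$. For example, implicit differentiation shows that $\rho_Z$ is regular to every order along $Z$.

The difference $f-f_0$ is a combination, with smooth coefficients, of generators of $I_Z^{m+1}$. So on compact sets $f$ is a limit of regular maps having the same $m$-jet along $Z$.
\end{para}

\begin{lemma}\label{sub}
Let $C$ be a submanifold of a variety $Y$, with an algebraic structure for which the inclusion is regular. Then $C$ is a subvariety of a refinement of $Y$.
\end{lemma}
\begin{proof}
Choose an isomorphism $\sigma$ of $C$ onto a subvariety of a sphere in $\R^a$, and extend it to a smooth map $Y\to\R^a$. The graph of $\sigma|_C$ is a subvariety of $Y\times\RP^a$, on which $(y,v)\mapsto\sigma(y)$ is regular. Approximate this map by a regular map $\Phi$ with the same values on that graph. Then $\Phi(y,\cdot)$ is a contraction of $\R^a$ for each $y$. Hence $\{(y,v)\in Y\times\R^a:v=\Phi(y,v)\}$ is a variety that contains the graph and projects diffeomorphically onto $Y$.
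\end{proof}

\begin{lemma}\label{rel}
Let $f:Y\to P\subset\R^a$ be a smooth map of varieties that is homotopic to a regular map $f_0$ and is regular to order $m$ along a subvariety $Z$. Then $f$ is a limit of maps $Y\to P$ that are regular on refinements of $Y$ and have the same $m$-jet as $f$ along $Z$.
\end{lemma}
\begin{proof}
This is a variant of Tognoli's construction. Approximate a smooth homotopy by a regular map $h:Y\times\R\to\R^a$ such that $h(\cdot,0)=f_0$ and $h(\cdot,1)$ has the same $m$-jet as $f$ along $Z$. Let $\eta$ be the square of the radius of a closed tubular neighborhood of $P$. Consider the algebraic subset of $Y\times\R\times P$ given by
\[h(y,t)-x\perp T_xP,\qquad |h(y,t)-x|^2=\eta\,t(1-t).\]
On it we have $0\leq t\leq1$ and $x=\rho_Ph(y,t)$. The function $|h-\rho_Ph|^2$ is small together with its derivatives, so the set is nonsingular and consists of two sheets. One is $t=0$. The other is $t=\tau(y)$, where $\tau-1$ is small and has zero $m$-jet along $Z$. The first sheet is algebraic, hence so is the second. It refines $Y$, and $x$ is the required map on it.
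\end{proof}

\begin{para}\label{formula}
Let $\pi:\widetilde Z=\Bl_CZ\to Z$ be a blow-up of codimension $c$. Let $\iota:E\to\widetilde Z$ be the exceptional divisor, let $q:E\to C$ be the projection, and put $\xi=\iota^*[E]_{\widetilde Z}$. For any manifold $Y$, every class on $Y\times\widetilde Z$ has the form
\[a=\pi^*\pi_*a+\iota_*\sum_{j=0}^{c-2}\xi^jq^*b_j,\qquad b_j\in H^*(Y\times C).\]
In particular, the blow-up of a totally algebraic variety along a totally algebraic subvariety is totally algebraic.
\end{para}

\begin{lemma}\label{component}
In {\rm(\ref{formula})}, assume that $Y$ and $Z$ are varieties and that $C$ is a subvariety. Let $(f,g):S\to Y\times\widetilde Z$ be a smooth map with $g$ transverse to $E$, and put $S_E=g^{-1}(E)$. Assume that $[S_E]_S=f^*y$ for an algebraic class $y$. If $[S]_{Y\times Z}$ and $[S_E]_{Y\times C}$ are algebraic, then so is $a=[S]_{Y\times\widetilde Z}$.
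\end{lemma}
\begin{proof}
The classes $\pi_*a$ and $q_*(\xi^l\iota^*a)=y^l[S_E]_{Y\times C}$ are algebraic. Hence $\sum_jq_*(\xi^{l+j+1})b_j$ is algebraic for all $l\geq0$. The class $q_*\xi^i$ is algebraic, vanishes for $i<c-1$, and equals $1$ for $i=c-1$. So $b_{c-2},\ldots,b_0$ are algebraic in turn.
\end{proof}

\subsection{Totally algebraic centers}
\begin{para}\label{classT}
Let $\T$ be the class of manifolds admitting a totally algebraic structure. A {\it $\T$-tower} is a tower whose centers belong to $\T$. By (\ref{NT}), a manifold belongs to $\T$ if it has a map to a totally algebraic variety that is surjective on cohomology. For a projective bundle over $Z\in\T$, there is such a map to some $Z\times\RP^a$. Thus $\T$ is stable under projective bundles.
\end{para}

\begin{lemma}\label{topT}
Let $W\to M$ be a $\T$-tower. Assume that there is a map $f$ from $W$ to a totally algebraic variety such that the image of $f^*$ contains the image of $H^*(M)$. Then $W\in\T$.
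\end{lemma}
\begin{proof}
For each $j$, embed $M_{j-1}$ in some $\RP^a$ so that $Z_j$ becomes a totally algebraic subvariety. Then $M_j$ embeds in the totally algebraic variety $Q_j=\Bl_{Z_j}\RP^a$, transversely to the exceptional divisor. By (\ref{formula}), the images of $H^*(M_{j-1})$ and $H^*(Q_j)$ span $H^*(M_j)$. Apply (\ref{classT}) to the product of $f$ with the maps $W\to Q_j$.
\end{proof}

\begin{prop}\label{mikhT}
The following hold in every dimension $n$.
\begin{enumerate}[\rm(1)]
\item Any two connected $n$-manifolds are joined by blow-ups and blow-downs with centers in $\T$.
\item For any tower $W\to M$ of $n$-manifolds, there is a tower $W'\to W$ such that $W'\to M$ is homotopic to the projection of a $\T$-tower.
\item Every $n$-manifold has a $\T$-tower whose top belongs to $\T$.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. Let $B\subset M$ be a center. Choose a $\T$-tower $B'\to B$ with $B'\in\T$, and let $M'\to M$ be the tower with the same centers. By (\ref{commute}) and (\ref{classT}), $M''=\Bl_{B'}M'$ is the top of $\T$-towers over both $M$ and $\Bl_BM$. With (\ref{mikh}), this proves (1).

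For (2), take $B$ to be the first center. Applying (\ref{cross}) over $\Bl_BM$, we get a tower over $M''$ that is shorter than $W\to M$ and whose top is the top of a tower over $W$. Induction on the length proves (2).

For (3), we may assume that $M$ is connected. By (\ref{mikh}) and (\ref{cross}), some manifold $W$ is the top of towers over both $M$ and $\RP^n$. By (2), we may assume that the second is a $\T$-tower, so $W\in\T$ by (\ref{topT}). Now apply (2) to $W\to M$, and then (\ref{topT}) to the resulting map $W'\to W$.
\end{proof}

\section{Algebraic towers}
\subsection{Ambient varieties}
\begin{df}\label{algtower}
An {\it algebraic tower} over a manifold $M$ is a tower, with algebraic structures on $Z_1,\ldots,Z_{k+1}$, satisfying the following axioms.
\begin{enumerate}[leftmargin=1.5cm]
\item[(A--1)] For every $i$, the image of $H^*(M)$ in $H^*(Z_i)$ consists of algebraic classes.
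\item[(A--2)] For $j<i$, the pullback of $[F_j]_{M_j\times Z_j}$ to $Z_i\times Z_j$ is algebraic.
\end{enumerate}
It is {\it rational} if its top refines the real locus of an iterated blow-up of $\mathbb P^n_\R$ along smooth centers.
\end{df}

\begin{para}
These conditions are unaffected by refinements and by the isotopies of (\ref{transverse}). They are also unaffected by transporting the structure of $Z_i$ along a diffeomorphism isotopic to the identity. For a transverse tower, the class in (A--2) is $[\Gamma_{ij}]_{Z_i\times Z_j}$, and its pushforward to $Z_i$ is $[\Gamma_{ij}]_{Z_i}$.
\end{para}

\begin{df}\label{ambient}
Consider a transverse tower with algebraic structures on $Z_1,\ldots,Z_l$, where $l\leq k$. An {\it ambient tower} of length $l$ consists of varieties $P_j$ and smooth embeddings $e_j:M_j\to P_j$, for $0\leq j\leq l$, such that
\begin{enumerate}[(i)]
\item $P_0$ refines some $\RP^N$, and $e_0(M)\subset\R^N$,
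\item for $j\geq1$, $e_{j-1}$ identifies $Z_j$ with a subvariety of $P_{j-1}$, and $P_j$ refines $\Bl_{Z_j}P_{j-1}$,
\item for $j\geq1$, $e_j$ is isotopic to the lift $\widetilde e_j:M_j\to P_j$ of $e_{j-1}$.
\end{enumerate}
We write $\pi_j:P_j\to P_{j-1}$ for the projection and $E_j$ for its exceptional divisor. The lift $\widetilde e_j$ is transverse to $E_j$, with preimage $F_j$.
\end{df}

\begin{lemma}\label{lift}
Suppose that an ambient tower of length $i-1$ is given. Let $f:Z_i\to Y$ be a smooth map to a variety such that, for all $j<i$,
\begin{enumerate}[\rm(i)]
\item $[Z_i]_Y$ and $[\Gamma_{ij}]_{Y\times Z_j}$ are algebraic,
\item $w(Z_i)$ and $[\Gamma_{ij}]_{Z_i}$ belong to $f^*H^*_\alg(Y)$.
\end{enumerate}
Then $Z_i$ has an algebraic structure for which an arbitrarily close approximation of $(f,e_{i-1}):Z_i\to Y\times P_{i-1}$ is regular. This structure satisfies {\rm(A--2)} for the index $i$. If $i\leq k$, the ambient tower extends to length $i$ after a small isotopy of $e_{i-1}$ and a refinement of $P_{i-1}$.
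\end{lemma}
\begin{proof}
Since $e_0$ is null-homotopic, $[Z_i]_{Y\times P_0}$ is algebraic. By (\ref{component}) and induction on $j$, so is $[Z_i]_{Y\times P_j}$ for $j<i$. The first assertion now follows from (\ref{NT}). The class in (A--2) is the pullback of $[E_j]_{P_j\times Z_j}$ along a map homotopic to a regular one, which gives the second. The third follows from isotopy extension and (\ref{sub}).
\end{proof}

\begin{para}\label{liftid}
For an algebraic tower, the lemma applies to the identity of $Z_i$. Its regular approximation is a diffeomorphism close to the identity. After transport along this diffeomorphism, the new structure refines the old one. The same remark applies whenever one component of $f$ is the identity.
\end{para}

\subsection{Existence of rational towers}
\begin{para}
A subvariety of a refinement of $X$ usually has singular Zariski closure in $X$. In a Euclidean space such singularities can be removed by approximation \cite{Ban26}, but in a general variety they cannot \cite{Ben20}. We resolve them instead.
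\end{para}

\begin{lemma}\label{resolve}
Let $\mathcal X$ be a smooth projective $\R$-scheme, let $Y$ refine $\mathcal X(\R)$, and let $C\subset Y$ be a subvariety of positive codimension. Then some iterated blow-up of $\Bl_CY$ along subvarieties refines the real locus of an iterated blow-up of $\mathcal X$ along smooth centers.
\end{lemma}
\begin{proof}
Let $\mathcal W\subset\mathcal X$ be the Zariski closure of $C$. By \cite{Hir64}, its strict transform becomes smooth after finitely many blow-ups, each with a smooth center contained in the singular locus of the current transform and along which the multiplicity is locally constant. We use induction on the number of these blow-ups.

The set $C$ is closed, constructible, and Zariski dense in $\mathcal W$. If $\mathcal W$ is smooth, it follows that $C=\mathcal W(\R)$, and $\Bl_CY$ refines $(\Bl_{\mathcal W}\mathcal X)(\R)$.

Otherwise, let $\mathcal Q$ be the first center, and regard $Q=\mathcal Q(\R)$ as a subvariety of $Y$. At a point of $Q\cap C$, the complexification of the analytic manifold $C$ is a branch of $\mathcal W(\C)$. The multiplicity is the sum of the multiplicities of the branches, each of which is upper semicontinuous. So every branch contains the germ of $\mathcal Q(\C)$. Hence the algebraic set $Q\cap C$ is open in $Q$. Thus $Q$ is the disjoint union of a subvariety of $C$ and a subvariety missing $C$.

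Put $Y_1=\Bl_QY$, and let $C_1$ be the strict transform of $C$. Then $Y_1$ refines $(\Bl_{\mathcal Q}\mathcal X)(\R)$, and $C_1$ is Zariski dense in the strict transform of $\mathcal W$. By (\ref{commute}), $\Bl_{C_1}Y_1$ is an iterated blow-up of $\Bl_CY$ along subvarieties. Apply the induction hypothesis to $C_1\subset Y_1$.
\end{proof}

\begin{thm}\label{exist}
Every connected manifold has a rational algebraic tower.
\end{thm}
\begin{proof}
The tower of length $0$ over $\RP^n$ is algebraic and rational. By (\ref{mikhT}(1)), it is enough to pass in both directions between $M$ and $M'=\Bl_BM$ when $B\in\T$. Fix a totally algebraic structure on $B$.

\step{I}{From $M'$ to $M$} Given a rational algebraic tower over $M'$, add $B$ as a first center. Then (A--1) is clear. The new classes in (A--2) come from $H^*(M')\otimes H^*(B)$, so they are algebraic by (A--1) for $M'$.

\step{II}{Structures on the intersections} Conversely, take a transverse rational algebraic tower over $M$, and use the notation of (\ref{cross}). Put $\Gamma^B_{ij}=\Gamma_{ij}\cap C_i$. For $i=1,\ldots,k+1$ in turn, we apply (\ref{lift}) to the tower over $B$ and the map
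\[f:C_i\to Z_i\times B.\]
Let us check its hypotheses, knowing that $C_j\to Z_j\times B$ is homotopic to a regular map for $j<i$.

The class $[C_i]_{Z_i\times B}$ is the pullback of $[B]_{M\times B}\in H^*(M)\otimes H^*(B)$, so it is algebraic by (A--1). The class $[\Gamma^B_{ij}]_{Z_i\times C_j}$ is the pullback of $[\Gamma_{ij}]_{Z_i\times Z_j}$. Its pushforward along the graph of $C_j\to B$ is $[\Gamma^B_{ij}]_{Z_i\times B\times C_j}$. This proves (i). For (ii), the class $[\Gamma^B_{ij}]_{C_i}$ is the restriction of $[\Gamma_{ij}]_{Z_i}$, and the normal bundle of $C_i$ in $Z_i$ is pulled back from $B$.

We obtain structures on the $C_i$ for which the classes $[\Gamma^B_{ij}]_{C_i\times C_j}$ are algebraic. After transporting the structure of $Z_i$ along a small isotopy, the inclusion of $C_i$ is regular. By (\ref{sub}), we may assume that $C_i$ is a subvariety. Then $Z'_i=\Bl_{C_i}Z_i$ is a variety. Let $E'_i$ be its exceptional divisor.

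\step{III}{The axioms over $M'$} The map $Z'_i\to M'$ is transverse to the exceptional divisor, with preimage $E'_i$. By (\ref{formula}), a class on $M'$ pulls back to the sum of a class coming from $M$ and classes $\iota_*(\xi^lq^*(b|_{C_i}))$ with $b\in H^*(B)$. These are algebraic, so (A--1) holds.

The hypersurface $\Gamma'_{ij}\subset Z'_i$ of the new tower is the transverse preimage of $\Gamma_{ij}$. Its map to $Z'_j$ is transverse to $E'_j$, with preimage $\Gamma'_{ij}\cap E'_i$. The class $[\Gamma'_{ij}]_{Z'_i\times Z_j}$ is the pullback of $[\Gamma_{ij}]_{Z_i\times Z_j}$. The class $[\Gamma'_{ij}\cap E'_i]_{Z'_i\times C_j}$ is obtained from $[\Gamma^B_{ij}]_{C_i\times C_j}$ by pulling back to $E'_i\times C_j$ and pushing forward. Both are algebraic. Hence (A--2) follows from (\ref{component}), with $Y=Z'_i$ and $y=[E'_i]_{Z'_i}$.

\step{IV}{Rationality} Apply (\ref{resolve}) to $C_{k+1}\subset Z_{k+1}$, and append the resulting blow-ups to the tower over $M'$. They are algebraic blow-ups, and the new centers and the new top map regularly to $Z'_{k+1}$. So both axioms persist, and the tower is now rational.
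\end{proof}

\section{Blowing down in class \texorpdfstring{$C^r$}{Cr}}
\subsection{A single center}
\begin{para}\label{setflat}
In this subsection, $P\subset\R^a$ is a variety, $M\subset P$ is a submanifold with normal bundle $\mathcal N$, and $Z\subset M$ is a subvariety of $P$ of smaller dimension than $M$. Put $\widetilde P=\Bl_ZP$ and $\widetilde M=\Bl_ZM$. Their exceptional divisors are $E$ and $F$, and both projections are written $\pi$.

Identify a tubular neighborhood of $M$ in $P$ with $\mathcal N$ so that $\rho_M$ is the bundle projection. Let $\mathcal L$ be the line bundle of $F$, with canonical section $\delta$. Then the total space of $\pi^*\mathcal N\otimes\mathcal L^{-1}$ is a tubular neighborhood of $\widetilde M$ in $\widetilde P$. On it, $E$ is the preimage of $F$, and
\[\pi(y,v)=(\pi(y),\delta(y)v).\]
\end{para}

\begin{prop}\label{flat}
Assume that $\mathcal N|_Z$ is isomorphic to an algebraic vector bundle. Let $\mathcal U$ be a $C^r$-open set of $C^r$ embeddings $M\to P$ containing the inclusion. After a small isotopy of $M$ fixing $Z$, there are
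\begin{enumerate}[\rm(i)]
\item a regular map $\nu$ from a refinement of $P$ to $P$, with $\nu|_M$ as close as desired to the inclusion,
\item a $C^r$-neighborhood $\widetilde{\mathcal U}$ of the inclusion $\widetilde M\to\widetilde P$,
\end{enumerate}
with the following property. For each $\widetilde g\in\widetilde{\mathcal U}$, there are $g\in\mathcal U$ and a $C^r$ diffeomorphism $\theta$ of $\widetilde M$, homotopic to the identity, such that
\[\nu\pi\widetilde g=g\pi\theta,\qquad g|_Z={\rm id},\qquad \widetilde g^{-1}(E)=\theta^{-1}(F).\]
\end{prop}
\begin{proof}
(I) {\it The jets of $M$.} Maps between algebraic vector bundles can be approximated by algebraic ones. So the normal bundle of $Z$ in $P$ has an algebraic splitting $T\oplus T'$ with $T'$ close to $\mathcal N|_Z$. The chart $(z,v)\mapsto\rho_P(z+v)$ is regular to every order along $Z$. In this chart, $M$ is near $Z$ the graph of a fiber-preserving map from $T$ to $T'$. Its Taylor coefficients along $Z$ are smooth sections of algebraic bundles. By a small isotopy, we make those of order $\leq r+1$ regular. Implicit differentiation then shows that $\rho_M$ is regular to order $r$ along $Z$.

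\step{II}{The map $\nu$} Extend $\rho_M$ from a small tubular neighborhood to a smooth self-map of $P$ homotopic to the identity, and let $\nu$ be an approximation given by (\ref{rel}). On that neighborhood, $R=\nu-\rho_M$ has zero $r$-jet along $Z$. So we can arrange
\[|D^iR|\leq\eta\,\dist(\cdot,Z)^{r+1-i}\qquad(0\leq i\leq r)\]
with $\eta$ as small as we wish.

\step{III}{The estimate} If $\widetilde{\mathcal U}$ is small, each of its elements has the form $\widetilde g=\omega\theta$, where $\theta$ is a $C^r$ diffeomorphism close to the identity and $\omega$ is a section of $\pi^*\mathcal N\otimes\mathcal L^{-1}$ of $C^r$ norm at most $1$. The section $\delta\omega$ descends to a continuous section $\sigma:M\to\mathcal N$ vanishing on $Z$. Put $g=\nu\sigma$. The three identities are clear, and $g={\rm id}+R\sigma$.

Choose local coordinates $(z,x)$ on $M$ with $Z=\{x=0\}$. Where $|x_1|$ is comparable to $|x|$, the fiber component of $\sigma$ is
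\[x_1\,\omega(z,x_1,x_2/x_1,\ldots,x_c/x_1).\]
Hence $\dist(\sigma,Z)\leq C|x|$ and $|D^j\sigma|\leq C|x|^{1-j}$ for $1\leq j\leq r$. Each term of $D^j(R\sigma)$ is a product of some $D^iR$ with $i$ derivatives of $\sigma$ of total order $j$. Therefore
\[|D^j(R\sigma)|\leq C'\eta\,|x|^{r+1-j}\qquad(0\leq j\leq r),\]
where $C'$ is independent of $\nu$ and $\omega$. So $g$ is of class $C^r$ across $Z$, and it belongs to $\mathcal U$ when $\eta$ is small.
\end{proof}

\subsection{The whole tower}
\begin{thm}\label{down}
Consider an algebraic tower over $M\subset\R^N$. There are a refinement $X'$ of its top, a regular map $\phi:X'\to\R^N$, and a finite union $D\subset X'$ of subvarieties of codimension one, with the following properties.
\begin{enumerate}[\rm(1)]
\item $\phi=g_0\varpi$, where $g_0:M\to\R^N$ is a $C^r$ embedding as $C^r$-close as desired to the inclusion, and $\varpi:X'\to M$ is a surjection homotopic to the projection of the tower.
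\item $K=\phi(D)$ is constructible, and $\phi$ induces a $C^r$ diffeomorphism $X'\setminus D\to g_0(M)\setminus K$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that the tower is transverse.

\step{I}{Going up} We construct an ambient tower together with $C^r$-open sets $\mathcal U_i$ of embeddings containing $e_i$. Let $e_0$ be the inclusion, and let $\mathcal U_0$ be a small neighborhood of it. Suppose that length $i-1$ has been reached, with $i\leq k$.

By (\ref{setflat}), the normal bundle $\mathcal N$ of $e_{i-1}$ is the pullback of that of $e_0$, twisted by the line bundles of the $F_j$. So $w(\mathcal N|_{Z_i})$ is algebraic by (A--1) and (A--2). Let $c:Z_i\to G$ be a map to a Grassmannian classifying $\mathcal N|_{Z_i}$. The ring $H^*(G)$ is algebraic and is generated by Stiefel--Whitney classes. The class of the graph of $c$ is the pullback of the diagonal of $G$, so it is algebraic. Its product with $[\Gamma_{ij}]_{Z_i\times Z_j}$ is $[\Gamma_{ij}]_{Z_i\times G\times Z_j}$. Hence (\ref{lift}) and (\ref{liftid}) apply to $({\rm id},c)$.

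After refinements and a small isotopy of $e_{i-1}$ inside $\mathcal U_{i-1}$, the center $Z_i$ is thus a subvariety of $P_{i-1}$, and $\mathcal N|_{Z_i}$ is isomorphic to an algebraic bundle. Now (\ref{flat}) gives a map $\nu_i$ and an open set $\mathcal U_i$. We define $P_i$ by blowing up the source of $\nu_i$.

\step{II}{Going down} By (\ref{liftid}) for $i=k+1$, some $g_k\in\mathcal U_k$ is regular on a refinement $X'$ of $M_k$. Define regular maps by
\[\phi_k=g_k,\qquad \phi_{i-1}=\nu_i\pi_i\phi_i,\qquad \phi=\phi_0.\]
Repeated use of (\ref{flat}) gives $g_i\in\mathcal U_i$ with $\phi_i(X')=g_i(M_i)$, and proves (1).

If each approximation in (I) is close enough relative to the preceding choices, then $\phi_i$ is $C^1$-close to the composite of $X'\to M_i$ with $\widetilde e_i$. So it is transverse to $E_i$, and $\phi_i^{-1}(E_i)$ is a subvariety of codimension one. Let $D$ be the union of these subvarieties.

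The map $\nu_i\pi_i$ sends $g_i(M_i)\cap E_i$ onto $Z_i$, and it sends the rest of $g_i(M_i)$ diffeomorphically onto $g_{i-1}(M_{i-1})\setminus Z_i$. Put
\[K_k=\emptyset,\qquad K_{i-1}=Z_i\cup\nu_i\pi_i(K_i\setminus E_i).\]
These sets are constructible by (\ref{parity}). By descending induction, $\phi_i$ is a $C^r$ diffeomorphism over $g_i(M_i)\setminus K_i$, and $\phi_i^{-1}(K_i)=\bigcup_{j>i}\phi_j^{-1}(E_j)$. The case $i=0$ is (2).
\end{proof}

\section{Regulous functions}
\subsection{Extension}
\begin{para}\label{Loj}
We use two standard facts repeatedly.
\begin{enumerate}[(1)]
\item Let $\beta$ be a continuous semialgebraic function on a locally closed semialgebraic set, and let $g$ be a continuous semialgebraic function on $\{\beta\neq0\}$. For large $k$, the extension of $\beta^kg$ by zero is continuous. This is the \L ojasiewicz inequality \cite[2.6.4]{BCR98}.
\item Suppose that a function vanishes on a closed set and is $C^r$ outside it, and that its derivatives of order $\leq r$ tend to zero along that set. Then it is $C^r$ everywhere.
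\end{enumerate}
The next two lemmas adapt the extension method of Koll\'ar and Nowak \cite{KN15}, see also \cite{FHMM16}. In this subsection, $X$ is any variety.
\end{para}

\begin{lemma}\label{cutoff}
Let $B'\subset B\subset X$ be the zero sets of nonnegative polynomials $\beta'$ and $\beta$. Put $S=B\setminus B'$, $\partial S=\overline S\setminus S$, and $\kappa=\beta'^k/(\beta'^k+\beta)$. Let $f$ be regular on $X\setminus B'$, and extend $\kappa f$ by zero on $B'$. For large $k$, this function is $C^r$ outside $\partial S$. If $f|_S$ tends to zero at $\partial S$, it is also continuous on $X$ for large $k$.
\end{lemma}
\begin{proof}
On $X\setminus B$, the derivatives of $\kappa f$ of order $\leq r$ are bounded by $C_k\beta'^{k-r}g$, where $g$ is continuous, semialgebraic, and independent of $k$. Applying (\ref{Loj}) on $X\setminus\overline S$ gives the first assertion.

For the second, choose $l$ and $C>0$ with $f^{2l}\leq C\beta'$ on $S$. The set $\Omega=\{x\notin B':f^{2l}\geq2C\beta'\}$ is closed in $X\setminus B'$, and $\beta>0$ on it. Outside $\Omega$, the function $f$ tends to zero along $B'$. On $\Omega$, we have $|\kappa f|\leq\beta'^k|f|/\beta$, and we apply (\ref{Loj}(1)) to $\overline\Omega$.
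\end{proof}

\begin{lemma}\label{extend}
Let $A\subset X$ be a closed constructible set contained in an algebraic set $B$, and let $f$ be regulous on $A$. There are regulous functions $\widetilde f$ and $\alpha\geq0$ on $X$, both regular outside $B$, such that $\widetilde f|_A=f$ and $\alpha^{-1}(0)=A$. They can be chosen so that $\widetilde f$ is $C^r$ outside $A$ and $\alpha$ is $C^r$ on $X$.
\end{lemma}
\begin{proof}
Filter $B$ by algebraic sets so that each stratum $S$ either misses $A$, or lies in $A$ and has $f|_S$ regular. Start with $\widetilde f=0$ and $\alpha=1$, and run through the strata in increasing order. If $S=B_i\setminus B_{i-1}$ lies in $A$, extend $(f-\widetilde f)|_S$ to a regular function $g$ on $X\setminus B_{i-1}$. Replace $\widetilde f$ by $\widetilde f+\kappa g$ and $\alpha$ by $(1-\kappa)\alpha$. Both $f-\widetilde f$ and $\alpha$ already vanish on $\partial S$, so (\ref{cutoff}) shows that the new functions are continuous, and $C^r$ outside $A$. At the end, replace $\alpha$ by a high power.
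\end{proof}

\begin{prop}\label{close}
Let $V\subset X$ be closed and constructible. There is a regulous $C^r$ map $z:X\to\R^b$, regular outside the Zariski closure of $V$, such that the graph of $z|_V$ is an algebraic set.
\end{prop}
\begin{proof}
We use induction on $\dim V$ and the blowing down construction of \cite[\S 2.6]{AK92}. Let $B$ be the Zariski closure of $V$. Choose an algebraic set $B'\subset B$ of smaller dimension such that $S=B\setminus B'$ is nonsingular, equidimensional, and contained in $V$. Put $V'=V\cap B'$. Let $z'$ be a solution for $V'$, with graph $W$ over $V'$, and let $\alpha$ be given by (\ref{extend}) for $V'\subset B'$. Put $y(x)=(x,z'(x),\alpha(x))$, and let $p$ be a polynomial with zero set $W\times0$.

The map $y|_S$ is regular and bounded. By resolution of singularities, it extends regularly to a variety $\widetilde S$ containing $S$ as a dense Zariski open subset. By continuity, $p(y)$ vanishes exactly on $\widetilde S\setminus S$. Choose an isomorphism $\sigma$ of $\widetilde S$ onto a subvariety of a unit sphere. By (\ref{cutoff}), $p(y)\sigma$ extends from $S$ to a regulous map $\zeta$ on $X$ that is regular outside $B'$ and $C^r$ outside $V'$. For large $m$, the map
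\[z=(z',\alpha,p(y)^m\zeta)\]
is $C^r$. Its graph over $V$ is the union of $W\times0\times0$ with the set of points $(y,s)=(y,p(y)^{m+1}\sigma)$ coming from $S$. The latter set is Zariski closed in $\{p\neq0\}$, since there $s/p(y)^{m+1}$ recovers the point of $\widetilde S$. The equation $|s|^2=p(y)^{2m+2}$ holds on the Zariski closure of the graph. So this closure meets $\{p=0\}$ only in $W\times0\times0$.
\end{proof}

\subsection{Moving a divisor}
\begin{prop}\label{move}
Let $X'$ be a subvariety of a sphere in $\R^a$, and let $D$ be a union of subvarieties $D_1,\ldots,D_k$ of codimension one in $X'$. There is a regular map $G:X'\times\R\to\R^a$ with $G(x,0)=x$ such that
\begin{enumerate}[\rm(1)]
\item $G^{-1}(D)$ has finite fibers over $X'$,
\item for every $C^1$-small function $h$ on $X'$, the image of $x\mapsto G(x,h(x))$ contains $D$.
\end{enumerate}
\end{prop}
\begin{proof}
(I) {\it An auxiliary blow-up.} Blow up $\RP^a$ along $D_1$. The strict transform of $X'$ is isomorphic to $X'$, and it meets the exceptional divisor transversely along $D_1$. Next blow up the copy of $D_2$ in it, and so on. We get $\pi:Q\to\RP^a$ and a regular lift $e:X'\to Q$.

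Let $e'$ be $C^1$-close to $e$. The preimage under $e'$ of the $j$th exceptional divisor is a hypersurface close to $D_j$. It maps to the center $D_j$ by a map close to a diffeomorphism, hence surjectively. So $\pi e'(X')\supset D$.

\step{II}{A spray} Each point of $Q$ has a Zariski neighborhood isomorphic to a Zariski open subset of $\R^a$, since blow-ups along subvarieties preserve this property, see \cite{BB14} and \cite[\S 2.1]{BK19}. We follow Gromov's localization argument \cite[\S 3.5]{Gro89}.

Let $R$ be the coordinate ring of $Q$ in an affine embedding. After shrinking, a chart $\varphi$ identifies some $R[1/\lambda]$ with a polynomial ring localized at one element. For a generator $z$ of $R$ and large $m$, Taylor expansion of numerator and denominator gives
\[z\bigl(\varphi^{-1}(\varphi(x)+\lambda(x)^mv)\bigr)=\frac{z+a_1}{1+a_2},\qquad a_1,a_2\in(v)R[v].\]
So this map of $(x,v)$ is regular near all of $Q\times0$. Composing such maps for finitely many charts, we get a map $s$ to $Q$, regular near $Q\times0\subset Q\times\R^d$, such that $s(x,0)=x$ and $s(x,\cdot)$ is a submersion at $0$.

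\step{III}{Restriction to a curve} Let $f$ be an equation of the nowhere dense set $\pi^{-1}(D)$. Write $fs$ as a quotient of polynomials whose denominator has no zero near $Q\times0$. For each $x$, the numerator is a nonzero polynomial in $v$ of degree less than a fixed integer $l$. It remains nonzero on the curve $c(t)=(t,t^l,\ldots,t^{l^{d-1}})$. For small $\eta>0$, the map
\[G(x,t)=\pi s\bigl(e(x),c(\eta t/(1+t^2))\bigr)\]
therefore satisfies (1), and it satisfies (2) by (I).
\end{proof}

\subsection{Sections of a refinement}
\begin{para}\label{companion}
In this subsection, $X'$ is a refinement of a variety $X$. By Zariski's main theorem, there is a complex algebraic set $T\subset X_\C\times\C^b$, defined over $\R$ and finite over an affine complexification $X_\C$, such that $X'$ is the real locus of a Zariski open subset of $T$ that is \'etale over $X_\C$. For $x\in X$, we call the points of $T\setminus X'$ above $x$ its {\it companions}.

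There is a real polynomial $u$ on $T$ with
\[|u|<1/5\text{ on }X',\qquad |u-1|<1/5\text{ at all companions}.\]
Indeed, over one point $x$ we can interpolate the values $0$ and $1$. The inequalities persist over nearby points, by finiteness and \'etaleness. We then patch with a polynomial approximation of a partition of unity on $X$.
\end{para}

\begin{prop}\label{section}
Let $\Sigma\subset X'\times\R$ be an algebraic set with finite fibers over $X'$. There is an arbitrarily $C^r$-small regulous $C^r$ function $h$ on $X'$ such that the closed constructible set
\[A=A(h)=\{x:(x,h(x))\in\Sigma\}\]
has the following properties.
\begin{enumerate}[\rm(1)]
\item The identity $X\to X'$ is regulous on $A$.
\item Outside $A$, the function $h$ is a polynomial in $u$ whose coefficients are regulous $C^r$ functions on $X\setminus A$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $\Sigma\neq\emptyset$. The plan is to keep $h$ small on $X'$ while making it so large at the companions that they cannot satisfy the equations of $A$.

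\step{I}{A filtration} Over an irreducible algebraic set $B\subset X$, the semialgebraic set $\Sigma$ has dimension at most $\dim B$. So it lies in a proper algebraic subset of $B\times\R$. By noetherian induction, there are algebraic sets $\emptyset=B_0\subset\cdots\subset B_s=X$ and polynomials $\Theta_i(x,t)$ on $X\times\R$ such that, over $B_i\setminus B_{i-1}$, the polynomial $\Theta_i$ vanishes on $\Sigma$ and its leading coefficient in $t$ has no zero.

We start with $h=0$ and proceed along the filtration. Put $B'=B_{i-1}$, $B=B_i$, and $A'=A(h)\cap B'$. Assume that (1) and (2) hold with $A'$ in place of $A$, and that the coefficients in (2) are regular outside $B'$. We will obtain the same for $B$ by a small change of $h$.

\step{II}{The correction} Let $\beta\geq0$ be a polynomial on $X$ with zero set $B'$. Apply (\ref{extend}) on $X$ to $A'\subset B'$ and $u|_{A'}$, obtaining $\widetilde u$ and $\alpha$. After dividing $\widetilde u$ by $1+c\alpha$ with $c$ large, we have $|\widetilde u|\leq1/4$. Then $\chi=2(u-\widetilde u)$ vanishes on $A'\subset X'$, and
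\[|\chi|\leq0.9\text{ on }X',\qquad |\chi|\geq1.1\text{ at all companions}.\]
By (\ref{Loj}(1)), there are $k$ and $C$ with the following property. For $x\in B\setminus B'$, the complex roots of $\Theta_i(x,\cdot)$ and the values of the polynomial $h$ at the companions of $x$ are bounded by $C\beta(x)^{-k}$. The compact set
\[\Omega=\{x:\dist((x,h(x)),\Sigma)\leq\beta(x)\}\]
meets $B'$ exactly in $A'$. So, enlarging $C$, we can choose $l$ with $\alpha^l\leq C\beta^{k+1}$ on $\Omega$. Put
\[h^+=h+\beta\chi^m/\alpha^l,\]
where the second term is zero on $A'$.

On $X'\setminus A'$, the derivatives of $\chi^m/\alpha^l$ of order $\leq r$ are bounded by a constant times $m^r|\chi|^{m-r}\alpha^{-l'}$, with the constant and $l'$ independent of $m$. A fixed power of $|\chi|$ is bounded by a multiple of $\alpha^{l'+1}$. So these derivatives are $O(m^r\,0.9^m\alpha)$. For large $m$, the function $h^+$ is therefore regulous, of class $C^r$, and $C^r$-close to $h$. Moreover $|h^+-h|\leq\beta$, so $A(h^+)\subset\Omega$ and $A(h^+)\cap B'=A'$. The conditions on the coefficients are clear.

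\step{III}{The companions} Put $S=A(h^+)\cap(B\setminus B')$, regarded as a subset of $T$. The relation $\Theta_i(x,h^+)=0$ holds on $S$, and its left side is a polynomial in $u$ with coefficients regular on $X\setminus B'$. At a companion of $x\in S$, however,
\[|h^+|\geq(1.1^m/C-C)\,\beta(x)^{-k}>C\beta(x)^{-k}\]
for large $m$. Hence no such companion lies in the Zariski closure of $S$ in $T$.

Let $S_1\subset S$ be constructible with irreducible Zariski closure $W\subset T$. The finite map $W\to X_\C$ has one-point fibers over a Zariski dense subset of its image, so it is birational onto its image. Thus the identity $X\to X'$ is regular on $S_1$ outside a subset of smaller dimension. By induction on the dimension, it is regulous on $S$. Being continuous, it is regulous on $A'\cup S=A(h^+)\cap B$.
\end{proof}

\section{Rational models}
\subsection{Proof of the main theorem}
\begin{thm}\label{final}
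The assertion of {\rm(\ref{main})} holds.
\end{thm}
\begin{proof}
By (\ref{exist}), $M$ has a rational algebraic tower. Let $X'$, $\phi$, $D$, and $K$ be given by (\ref{down}), and put $V_0=\phi(X')$. Then $X'$ refines a rational variety $X$. Embed $X'$ in a sphere of $\R^a$, and write $j:X\to X'\subset\R^a$ for the identity.

\step{I}{Moving $D$} Take $G$ from (\ref{move}), and take $h$ and $A$ from (\ref{section}) for $\Sigma=G^{-1}(D)$. Put
\[g(x)=G(j(x),h(x)),\qquad\psi=\rho_{X'}g,\qquad\Phi=\phi\psi.\]
Then $\psi:X\to X'$ is a semialgebraic $C^r$ diffeomorphism close to the identity. We have $g^{-1}(D)=A$ and $g(X)\supset D$, so $\psi=g$ on $A$ and $\psi(A)=D$. Hence $\Phi$ maps $A$ onto $K$ and induces a $C^r$ diffeomorphism $X\setminus A\to V_0\setminus K$. By (\ref{section}(1)), $\Phi|_A$ is regulous for the structure $X$.

By (\ref{extend}), choose a regulous extension $j_0:X\to\R^a$ of $j|_A$ that is $C^r$ outside $A$, and a regulous $C^r$ function $\alpha\geq0$ with zero set $A$. Call a $C^r$ map on $X\setminus A$ {\it $l$-flat} if its derivatives of order $\leq r$ are $O(\alpha^l)$.

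\step{II}{Descent to $X$} We claim that for every $l\geq1$ there is a regulous map $\gamma:X\to\R^N$, equal to $\Phi$ on $A$, such that $\gamma-\Phi$ is $l$-flat.

By (\ref{jets}), there is a regular map $\phi'$ on $\R^a$ with the same $m$-jet as $\phi\rho_{X'}$ along $X'$. Since $g(A)\subset X'$, the map $\phi'g-\Phi$ is $l$-flat for large $m$. Fix such an $m$, and extend $G$ and $u$ to regular maps on $\R^a\times\R$ and $\R^a$. Write $h=\sum c_\mu u^\mu$ as in (\ref{section}(2)), and put
\[\Psi(x,y)=\phi'G\Bigl(y,\sum c_\mu(x)u(y)^\mu\Bigr),\qquad x\in X\setminus A,\ y\in\R^a.\]
This map is regulous, and $\Psi(x,j(x))=\phi'g(x)$. The map $\partial_y\Psi$ is semialgebraic and $C^r$. So for $|y-j(x)|\leq1$, its derivatives of order $\leq r$ are bounded by a constant times a fixed power of $1/\alpha$.

By implicit differentiation, all derivatives of $j$ are regular on $X'$. Thus $(x,y)\mapsto j(x)$ is regular to every order along the graph of $j$, which is a subvariety of $X\times\R^a$. Let $J$ be a regular map with the same $m'$-jet along this graph, and put $j_1(x)=J(x,j_0(x))$. The derivatives of $j_1-j$ of order $\leq r$ are
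\[O\bigl(|j_0-j|^{m'+1-r}\alpha^{-c}\bigr),\]
with $c$ independent of $m'$. Since $j_0=j$ on $A$, we can make $j_1-j$ as flat as we wish. For large $m'$, the map $\Psi(x,j_1(x))-\Psi(x,j(x))$ is then $l$-flat. So $\gamma(x)=\Psi(x,j_1(x))$, extended by $\Phi$ on $A$, proves the claim.

\step{III}{A constructible model} The function $\alpha$ descends to a continuous semialgebraic function on $V_0$ with zero set $K$. By (\ref{Loj}(1)), the derivatives of $\Phi^{-1}$ of order $\leq r$ on $V_0\setminus K$ grow at most like a power of $1/\alpha$. Hence there is an $l$ such that, for every $C^r$ map $f$ on $X$, the map $\alpha^lf$ descends to a $C^r$ map on $V_0$ of norm at most $C\|f\|_{C^r}$.

Apply (II) with an exponent so large that $(\gamma-\Phi)/\alpha^l$ extends to a $C^r$ map on $X$. Subtracting from $\gamma$ the product of $\alpha^l$ with a polynomial map, we make this quotient as $C^r$-small as we wish. For small $\eta>0$, put
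\[\Lambda(x)=\bigl(\gamma(x),\ \eta\alpha(x)^l,\ \eta\alpha(x)^lx\bigr),\]
where $x$ also stands for the coordinates of $X$. By the choice of $l$, the map $\Lambda$ descends to a $C^r$ embedding of $V_0$ that is $C^r$-close to the inclusion. Its image is
\[V_1=(K\times0)\cup\Lambda(X\setminus A),\]
which is constructible by (\ref{parity}).

\step{IV}{An algebraic model} Apply (\ref{close}) to $V_1$, regarded as a subset of a projective space, and let $V$ be the graph of a small nonzero multiple of $z|_{V_1}$. Then $V$ is an algebraic set, and it is the image of a $C^r$ embedding of $M$ as close as desired to the inclusion.

The induced map $X\to V$ is regulous and surjective. On a dense Zariski open subset of $X$ it is regular, and it has a regular left inverse given by ratios of the coordinates of $\Lambda$. The image of that subset is dense in $V$. So $V$ is irreducible and birational to $X$, which proves (\ref{main}(1)).

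Finally, $X\to V\cong M$ is homotopic to the projection of the tower, which has degree one. So every homology class of $V$ is the pushforward of its pullback to $X$, and this pullback is algebraic by (A--1). On a suitable resolution of any irreducible algebraic subset of $X$, the map to $V$ is regular. Hence the pushforward is algebraic, which proves (\ref{main}(2)).
\end{proof}

\subsection{Sharpness}
\begin{prop}\label{sharp}
Neither conclusion of {\rm(\ref{main})} holds for all $M$ when $r=\infty$.
\end{prop}
\begin{proof}
Let $V$ be an algebraic set that is a closed $C^\infty$ submanifold. Being semialgebraic, it is analytic \cite[8.1.8]{BCR98}. At each point, its complexification is a smooth branch of the projective Zariski closure. So $V$ lifts to the smooth locus of the normalization, and hence to a resolution $\mathcal V$ that is an isomorphism over this locus. The lift is open and closed in $\mathcal V(\R)$. Its complement lies over the singular locus of the Zariski closure, so it is empty.

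Thus $\mathcal V(\R)\to V$ is a regular diffeomorphism from a nonsingular model. If $V$ is rational, then so is $\mathcal V$. If the homology of $V$ is algebraic, then taking preimages shows that $\mathcal V(\R)$ is totally algebraic. The first is impossible for an orientable surface of genus $2$ by \cite{Com14}, and the second is impossible for the manifolds of \cite{BD84,Tei95}.
\end{proof}

\end{document}
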